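\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sYY}{s_{\mathrm{YY}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Approach to equilibrium for the $q$-boson system]
{Approach to equilibrium for the infinite $q$-boson system with ergodic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}


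\begin{abstract}
We prove that the infinite interacting $q$-boson chain, started from any ergodic state of finite density with a non-resonant distribution of rapidities, approaches the maximal entropy allowed by its conservation laws, namely the Yang-Yang entropy. For regular rapidity distributions, all local observables converge to their values in the generalized Gibbs ensemble. No clustering of the initial state and no time average are needed. The proof uses the Hall-Littlewood transform to compare entropies of $q$-bosons with those of free fermions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
The $q$-boson system is an integrable chain of interacting bosons that discretizes the Lieb-Liniger gas \cite{BIK}. Its Bethe Ansatz eigenfunctions are Hall-Littlewood polynomials \cite{Ts,D1}, and for finitely many particles the resulting harmonic analysis is well understood. On the infinite lattice there is a Plancherel theorem \cite{DE1,BCPS}. On a finite chain with open ends, van Diejen and Emsiz proved that the Bethe states form an orthogonal basis, and they deduced the same for the Robin Laplacian on a hyperoctahedral Weyl alcove \cite{DE2}. The norms have since been computed as well \cite{D2,D3}.

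Ever since the work of Yang and Yang \cite{YY}, a principal motive for such completeness theorems has been to understand the gas at positive density. The basic dynamical conjecture is that an infinite integrable system forgets everything about a homogeneous initial state except its distribution of rapidities. The limit should be the state of maximal entropy with that distribution, called the generalized Gibbs ensemble \cite{RDYO,EF}. This has been proved for free particles with clustering initial data \cite{LR,CDEO,GEF,MS}. For $q$-bosons the ensemble was studied by Pozsgay \cite{P}. Pozsgay and Eisler \cite{PE} verified the conjecture for homogeneous Fock states and a class of observables at the degenerate parameter value $t=0$, where the model maps to free fermions. The general theory of approach to equilibrium \cite{Do,JPT,JPS} identifies the limit under hypotheses on the long-time behavior, which remain to be checked in each model. We are not aware of a published proof of the conjecture for a Bethe Ansatz chain whose scattering phase couples the rapidities nontrivially.

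Our goal is to prove it for the $q$-boson system at every coupling $0<t<1$, with the volume sent to infinity before the time. The initial state may be any ergodic state of finite density, pure or mixed, with arbitrarily slow decay of correlations. The entropy statement has one further hypothesis, a non-resonance condition on the rapidity distribution, which holds on an open dense set. Convergence of all local observables is obtained when the distribution is moreover regular. As a by-product, the ergodic stationary states satisfying these conditions are classified.

The Hall-Littlewood transform turns the dynamics into that of free fermions, but it destroys locality. We show that cutting the chain at a bond corresponds to cutting the fermionic phase space along a curve, at a sublinear cost in entropy. The position of the curve depends on the rapidities on either side. At late times a window of the chain then collects narrow bands of rapidities from distant regions, and we prove that narrow bands of any ergodic state have almost maximal entropy. Several ideas are borrowed. The effective velocity and the change to free coordinates come from generalized hydrodynamics \cite{CDY,BCDF,DH}. The separation of entropy by velocities is the quasi-particle picture of \cite{AC}; for the classical ideal gas it was used to classify stationary states in \cite{ES}. The treatment of a single band adapts the monogamy arguments behind quantum de Finetti theorems \cite{BH} and the fermionic central limit theorem (cf. \cite{GEF}).

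Section \ref{sec2} states the results and Section \ref{sec3} recalls the Hall-Littlewood transform. Section \ref{sec4} derives the gluing formula on which everything else rests. It is applied to the entropy of rapidity bands in Section \ref{sec5}, to macroscopic intervals in Section \ref{sec6}, and to the fine distribution of the rapidities in Section \ref{sec7}. Section \ref{sec8} treats narrow bands, and the two main theorems are proved in Sections \ref{sec9} and \ref{sec10}. Estimates that concern free fermions only are collected in Appendices \ref{appA} and \ref{appB}.

\section{Main result}\label{sec2}
Fix $t=q^2\in(0,1)$ and put $[m]=(1-t^m)/(1-t)$. Each site $x\in\mathbb{Z}$ carries a copy of $\ell^2(\mathbb{Z}_{\geq0})$, with number operator $N_x$ and bounded annihilation operator $\beta_x|m\rangle=\sqrt{[m]}\,|m-1\rangle$. The commuting charges $Q_k$ are generated by the monodromy matrix element (cf. \cite[Sec. 7]{DE2})
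\begin{equation}\label{charges}
\sum_{r\geq 0}\ \sum_{x_1<y_1<\cdots<x_r<y_r}\ \prod_{i=1}^r(1-t)u^{y_i-x_i}\beta^*_{y_i}\beta_{x_i}
=\exp\Bigl(\sum_{k\geq1}\frac{1-t^k}{k}u^kQ_k\Bigr),
\end{equation}
together with $Q_{-k}=Q_k^*$ and $Q_0=N=\sum_xN_x$. For $k\ne0$, the charge $Q_k$ is the sum of the translates of a bounded local operator $q_k$ (Lemma \ref{local:lem}). We put $q_0=N_0$, and $Q(f)=\sum_kf_kQ_k$ for $f(\xi)=\sum_kf_ke^{ik\xi}$.

The Hamiltonian is $H=Q(E)$, where $E\neq0$ is a real trigonometric polynomial of mean zero. The usual $q$-boson Hamiltonian
\begin{equation}\label{H}
H=\sum_x\bigl(\beta_x\beta^*_{x+1}+\beta_x^*\beta_{x+1}\bigr)
\end{equation}
corresponds to $E=2\cos\xi$. The interaction is bounded and of finite range, so the infinite-volume dynamics exists and obeys a Lieb-Robinson bound \cite{NSY}.

By a \emph{state} of the infinite chain we mean a locally normal, translation-invariant state $\omega$ of finite density $d=\omega(N_0)$. It is \emph{ergodic} if it is extremal among these. We write $\omega^\tau$ for the state at time $\tau$, $\omega_I$ for the density matrix of an interval $I$, and $s(\omega)=\lim_rS(\omega_{[0,r)})/r$ for the mean entropy. Integrals over the circle $\mathbb{T}$ and convolutions are taken with respect to $\mathrm{d}\xi/2\pi$.

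The \emph{root density} $\rho$ of $\omega$ is defined by $\int e^{ik\xi}\rho=\omega(q_k)$, $k\in\mathbb{Z}$. Put
\begin{equation*}
K(\xi)=\frac{1-t^2}{|1-te^{i\xi}|^2},\qquad \rho_s=1+K*\rho,\qquad \nu=\rho/\rho_s .
\end{equation*}
We will see that $\rho$ is a function with $0\leq\nu\leq1$. Its \emph{Yang-Yang entropy} is
\begin{equation*}
\sYY(\rho)=\int\rho_s\,h(\nu),\qquad h(\nu)=-\nu\log\nu-(1-\nu)\log(1-\nu).
\end{equation*}
The effective velocity $v$ and the dressed momentum $p$ are given by
\begin{equation}\label{velocity}
\rho_sv=-E'+K*(\rho v),\qquad p'=\rho_s/(1+d),\quad p(0)=0.
\end{equation}
The first equation has a unique bounded solution by contraction, and this solution is analytic and nonconstant. The map $p$ is an analytic diffeomorphism of $\mathbb{T}$. We call $\rho$ \emph{resonant} if $v\circ p^{-1}$ is invariant under a reflection or a nontrivial rotation of $\mathbb{T}$.

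\begin{theorem}[Maximal Entropy]\label{entropy:thm}
Let $\omega$ be an ergodic state with non-resonant root density $\rho$. Then
\begin{equation}\label{main}
\liminf_{\tau\to\infty}S\bigl(\omega^\tau_{[0,r)}\bigr)\geq r\,\sYY(\rho)\qquad\text{for all }r\geq1 .
\end{equation}
Every limit point of $\omega^\tau$ as $\tau\to\infty$ is a state with root density $\rho$ and mean entropy $\sYY(\rho)$. No state with root density $\rho$ has a larger mean entropy.
\end{theorem}

Call $\rho$ \emph{regular} if $\rho\in C^2$ and $0<\nu<1$ everywhere. In that case we define $\se$ and $\sw$ through the Yang-Yang equation
\begin{equation*}
\nu=(1+e^{\se})^{-1},\qquad \se=\sw-K*\log(1+e^{-\se}).
\end{equation*}

\begin{theorem}[Relaxation]\label{relax:thm}
Suppose in addition that $\rho$ is regular. Then the functional $s(\omega')-\sum_k\sw_k\,\omega'(q_k)$ has a unique maximizer $\omega^{\mathrm{GGE}}_\rho$ among all states, and
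\begin{equation*}
\lim_{\tau\to\infty}\omega^\tau(A)=\omega^{\mathrm{GGE}}_\rho(A)
\end{equation*}
for every bounded local observable $A$.
\end{theorem}

The limit is thus the equilibrium state of the conserved quantity $Q(\sw)$, formally $e^{-Q(\sw)}/Z$. For stationary initial data the two theorems give the following.

\begin{corollary}[Stationary States]
An ergodic stationary state with non-resonant root density $\rho$ has mean entropy $\sYY(\rho)$. If $\rho$ is also regular, the state equals $\omega^{\mathrm{GGE}}_\rho$.
\end{corollary}

\begin{remark}
Let $H$ be given by Eq. \eqref{H}, and let $v_k$ denote the Fourier coefficients of $v\circ p^{-1}$. Resonance forces $\im(v_1^2\bar v_2)=0$. Expanding Eq. \eqref{velocity} to first order gives $v_1=-i+O(d)$ and
\begin{equation*}
\im(v_1^2\bar v_2)=(2t-t^2)\re\rho_1+(t^2-\tfrac23t^3)\re\rho_3+O(d^2).
\end{equation*}
Hence a state of small density is non-resonant as soon as its energy density $2\re\rho_1$ exceeds $d$ in modulus. The left-hand side is continuous in $\rho$ and analytic along segments. So the non-resonant densities contain an open dense subset of the convex set $\{0\leq\rho\leq\rho_s\}\subset L^1$.
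\end{remark}

\begin{remark}
For the Hamiltonian \eqref{H}, a density with $\rho(\pi-\xi)=\rho(\xi)$ is resonant. This includes the constant densities, to which our theorems therefore do not apply. Some restriction is to be expected. If $\beta|\alpha\rangle=\alpha|\alpha\rangle$ with $|\alpha|^2<1/(1-t)$, the pure product state $\bigotimes_x|i^x\alpha\rangle$ is annihilated by all $\beta_{x-1}+\beta_{x+1}$, and hence it is stationary (compare the spin helices of \cite{PZK}). Its root density has the above symmetry.
\end{remark}

\section{Hall-Littlewood transform}\label{sec3}
In this section we map finite configurations of $q$-bosons to fermions, and we express the operation of joining two intervals in the fermionic picture.

\subsection{Notation}
Let $\hh=L^2(\mathbb{T})$, with variable $z=e^{i\xi}$, and let $\Lambda=\Lambda(\hh)$ be its fermionic Fock space. We use the customary symbols $c$, $c^*$, $\Gamma$ and $\dG$. Functions act on $\hh$ by multiplication. For $I\subset\mathbb{Z}$, let $P_I$ project on the span of the $z^y$, $y\in I$. We put $|f|=\sum_k|k||f_k|$ and $\|f\|_{1/2}^2=\sum_{k\geq1}k|f_k|^2$. The trace norm is $\|\cdot\|_1$. For a fermionic state $\Omega$ and a projection $\sy$, the entropy of the restriction of $\Omega$ to the modes in the range of $\sy$ is denoted by $S_\sy(\Omega)$.

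\subsection{The transform}
Let $\mathcal{F}$ be the Hilbert space with orthonormal basis $|\lambda\rangle$, where $\lambda_1\geq\cdots\geq\lambda_n$ are the positions of finitely many particles. Let $m_x$ be the multiplicity of $x$ in $\lambda$, and let $\mathcal{F}_I$ be the subspace of configurations inside $I$. Define
\begin{equation}\label{U}
U|\lambda\rangle=\Bigl(n!\prod_x[m_x]!\Bigr)^{-1/2}\sum_{\sigma\in S_n}\operatorname{sgn}(\sigma)\,\sigma\Bigl(z^\lambda\prod_{i<j}\frac{z_i-tz_j}{|z_i-tz_j|}\Bigr).
\end{equation}
This is a multiple of $P_\lambda(z;t)\prod_{i<j}(z_i-z_j)/|z_i-tz_j|$, where $P_\lambda$ is the Hall-Littlewood polynomial. By the orthogonality relations \cite[\S10]{M2}, the map $U:\mathcal{F}\to\Lambda$ is unitary (cf. \cite{DE1}). By the Pieri rule \cite[III.5]{M1}, the left-hand side of Eq. \eqref{charges} becomes multiplication by $\prod_i(1-tuz_i)/(1-uz_i)$. Therefore
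\begin{equation*}
UQ(f)U^*=\dG(f),\qquad Ue^{-i\tau H}U^*=\Gamma(e^{-i\tau E}).
\end{equation*}

\begin{lemma}\label{local:lem}
For $k\geq1$, $Q_k$ is a translation-invariant sum of bounded terms. Each term is supported on an interval of at most $k+1$ sites and moves particles across every bond of that interval.
\end{lemma}
\begin{proof}
Give each bond its own variable $u_b$ in Eq. \eqref{charges}. If $u_b=0$, the left-hand side is a product of two commuting factors, one on each side of $b$, and its logarithm is additive. So only monomials supported on consecutive bonds occur in the logarithm. The exponent of $u_b$ is the number of particles moved across $b$.
\end{proof}

It follows that the compression $Q_k(I)$ of $Q_k$ to $\mathcal{F}_I$ is the sum of the terms inside $I$. Up to errors bounded in terms of $k$ alone, $Q_k(I)$ agrees with $Q_k$ on $\mathcal{F}_I$, is additive over adjacent intervals, and commutes with any fixed bounded function of a single $N_x$. We refer to these facts as \emph{locality}. The lemma also shows that $\omega^\tau(q_k)$ does not depend on $\tau$: the translates of $[H,q_k]$ add up to zero on $\mathcal{F}$, so their sum over a long interval is bounded.

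\begin{lemma}[Confinement]\label{confine:lem}
If $\psi\in\mathcal{F}_{[-D,D]}$ is a unit vector with at most $D$ particles, then $\|(1-\Gamma(P_{[-R,R]}))U\psi\|\leq e^{-cR}$ for $R\geq CD$.
\end{lemma}
\begin{proof}
In each variable, $U\psi$ is a Laurent polynomial of degree at most $2D$ times $\prod_j|z-tz_j|^{-1}$. This product continues analytically to $t^{1/2}\leq|z|\leq t^{-1/2}$, with modulus between $e^{-CD}$ and $e^{CD}$. Now apply Cauchy's estimate.
\end{proof}

Throughout, $B=P_{[-CD,CD]}$ with a sufficiently large constant $C$.

\subsection{Joining two half-lines}
Define $\mu\in\ell^2$ by $\mu_k=t^{k/2}k^{-1/2}\sum_iz_i^k$, $k\geq1$. For a second set of variables $z'$ we have
\begin{equation*}
\langle\mu,\mu'\rangle=\sum_k\mu_k\bar\mu_k'=-\sum_{i,j}\log(1-tz_i/z'_j).
\end{equation*}
Cut the chain between $x-1$ and $x$. The subscripts $+$ and $-$ refer to the right and left sides, which contain $n_\pm$ particles. Identify $\Lambda\otimes\Lambda$ with $\Lambda(\hh\oplus\hh)$ and let $\Sigma(f\oplus g)=f+g$, so that $\Gamma(\Sigma)$ is the wedge product. Separating in Eq. \eqref{U} the factors that involve both sides gives
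\begin{equation}\label{shuffle}
U(\psi_+\otimes\psi_-)=\Gamma(\Sigma)\,e^{i\Theta}(U\psi_+\otimes U\psi_-),\qquad e^{i\Theta}=\Gamma(z^{n_-}\oplus1)\,e^{-i\im\langle\mu_-,\mu_+\rangle}.
\end{equation}

Let $1_\pm$ project $\mathcal{F}$ on the configurations in the two half-lines. With $(t;t)_m=(1-t)^m[m]!$ we put
\begin{equation*}
W_+=U\,1_+(t;t)_{N_x}^{-1}\,U^*,\qquad W_-=U\,1_-(t;t)^{-1}_{N_{x-1}}\,U^*,\qquad W=W_+\otimes W_-.
\end{equation*}

\begin{lemma}\label{cauchy:lem}
The integral kernel of $W_\pm$ is that of $\Gamma(P_\pm)$ multiplied by
\begin{equation*}
\exp\bigl(\tfrac12\|\mu-\mu'\|^2\mp i\im\langle\mu,\mu'\rangle\bigr),
\end{equation*}
where $P_+=P_{[x,\infty)}$ and $P_-=P_{(-\infty,x+n_--2]}$.
\end{lemma}
\begin{proof}
Take $x=0$. The Cauchy identity \cite[III.4]{M1} reads
\begin{equation*}
\sum_{\lambda_n\geq0}\prod_{y\geq1}(t;t)_{m_y}\,P_\lambda(z;t)\overline{P_\lambda(z';t)}=e^{-\langle\mu,\mu'\rangle}\prod_{i,j}(1-z_i/z_j')^{-1}.
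\end{equation*}
Combine it with Cauchy's determinant and with $e^{\|\mu\|^2}=(1-t)^{-n}\prod_{i<j}|z_i-tz_j|^{-2}$. This gives the claim for $W_+$. The reflected configuration of $\lambda$ is mapped by $U$ to $\pm\prod_iz_i^{n-1}\,\overline{U|\lambda\rangle}$, which gives the claim for $W_-$.
\end{proof}

We will work with the operator
\begin{equation*}
G=\Gamma(\Sigma)e^{i\Theta}W:\Lambda\otimes\Lambda\to\Lambda .
\end{equation*}
By Eq. \eqref{shuffle} we have $G=G_0W$, where the partial isometry $G_0$ joins the two half-lines. The spectrum of $W$ lies in $\{0\}\cup[1,C_0]$, with $C_0=(t;t)_\infty^{-2}$. To recover $G_0$ we use the polynomials
\begin{equation}\label{polar}
\pi_j(s)=C_0^{-1}\sum_{i<j}\binom{2i}{i}4^{-i}(1-s/C_0^2)^i .
\end{equation}
They satisfy $0\leq\sqrt s\,\pi_j(s)\leq1$ on $[0,C_0^2]$ and $\sqrt s\,\pi_j(s)\geq1-e^{-cj}$ on $[1,C_0^2]$.

\section{Gluing formula}\label{sec4}
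This section writes $G$ as a small superposition of free fermion operators. Let $D$ be large, and fix a sector with $n_++n_-\leq D$ and a cut with $|x|\leq D$. An operator of norm $O(e^{-D^{1.1}})$ is called \emph{negligible}.

Choose $k_D=O(\log D)$ such that $t^{k_D/2}\leq D^{-5}$. A \emph{reference point} is a pair $a=(a_+,a_-)$ of sequences that are bounded by $CD$ and vanish for $k>k_D$. For $R>0$, its \emph{window} is the multiplication operator
\begin{equation*}
\chi_{a,R}=\prod_{\delta}\pi^{-1/2}\int_{-R}^Re^{-(\delta-y)^2}\mathrm{d}y,
\end{equation*}
where $\delta$ runs over the real and imaginary parts of $\mu_{\pm,k}-a_{\pm,k}$, $k\leq k_D$. Windows centered on a grid of mesh $2R$ form a partition of unity. Up to a negligible error, only $e^{C\log^2D}$ of them are needed.

For $b\in\ell^2$ let $u_b$ be the unimodular function with $\Gamma(u_b)=e^{i\im\langle\mu,b\rangle}$. Put
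\begin{equation*}
g_+=z^{n_-}u_{a_-},\qquad g_-=u_{a_+}^{-1},\qquad P^+_a=u_{a_--a_+}P_{[x+n_-,\infty)}u_{a_--a_+}^{-1},\qquad P_a^-=1-P_a^+ .
\end{equation*}

\begin{proposition}[Gluing Formula]\label{glue:prp}
Let $D^{0.6}\leq R\leq D$. Up to a negligible operator,
\begin{equation*}
G\chi_{a,R}=\int c^*(f_1)\cdots c^*(f_j)\,\Gamma(V)\,c(f_j')\cdots c(f_1')\,\mathrm{d}\alpha .
\end{equation*}
Here $\alpha$ is a complex measure with $\int100^j\,\mathrm{d}|\alpha|\leq e^{CR}$, the $f_i$ and $f'_i$ are unit vectors, and
\begin{equation*}
V=\Sigma\bigl(P_a^+g_+e^{i\vartheta_+}\oplus P_a^-g_-e^{i\vartheta_-}\bigr),\qquad|\vartheta_\pm|\leq CR,\quad\|\im\vartheta_\pm\|_\infty\leq1/D.
\end{equation*}
\end{proposition}

\begin{proof}
Write $\mu_\pm=a_\pm+\delta_\pm$ for the variables at the output of $W$, and use primes for those at the input. The phases in Eq. \eqref{shuffle} and Lemma \ref{cauchy:lem} split into a constant, multipliers $\Gamma(u_{a_\pm}^{\pm1})$, and the residual phase
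\begin{equation*}
\phi=-\im\langle\delta_-,\delta_+\rangle-\im\langle\delta_+,\delta_+'\rangle+\im\langle\delta_-,\delta'_-\rangle .
\end{equation*}
Together with $z^{n_-}$, the multipliers turn $P_+$ into $P_a^+g_+$. They turn $P_-$ into $P_a^-g_-$ up to a term of rank one.

\emph{Step 1: the residual phase.} We claim that $\Xi=\chi_{a,4R}(\mu)\chi_{a,R}(\mu')e^{i\phi}$ is a superposition of products of multipliers $\Gamma(e^{i\vartheta})$, one for each of the four sets of variables. The total mass, weighted by the norms of the multipliers, is at most $e^{C\log^2D}$. The terms that violate $|\vartheta|\leq CR$ or $\|\im\vartheta\|_\infty\leq1/2D$ have weighted mass at most $e^{-cR^2}$.

Indeed, $\Xi$ is a product over $k$. For $k\leq k_D$ the factor is an entire function of eight real variables. Shifting contours bounds its Fourier transform by $(CR)^8e^{-c(|b|-CR)_+^2}$. Each plane wave is a constant times a multiplier, and $|\vartheta|$ is at most $C$ times the largest frequency.

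For $k>k_D$ the factor is a product of terms $e^{\pm ixy}$ with $|x|,|y|\leq Dt^{k/2}$. Here we use $e^{\pm ixy}=\mathbb{E}\,e^{\pm ix\zeta+y\bar\zeta}$ with independent standard complex Gaussians. The resulting multipliers have bounded expected norm. They satisfy the required bounds unless some $|\zeta|$ exceeds $kD$. This proves the claim. The same argument applies if some terms of $\phi$ are omitted, and for all $R\leq CD$.

\emph{Step 2: the modulus.} Let the $\zeta_k$ have independent standard normal real and imaginary parts, and define the real random function $\varphi$ by $\dG(\varphi)=\re\langle\mu,\zeta\rangle$. Then multiplying the kernel of $\Gamma(P_\pm)$ by $e^{\|\mu-\mu'\|^2/2}$ produces $\mathbb{E}\,\Gamma(e^\varphi P_\pm e^{-\varphi})$. We have $2\|\varphi\|^2_{1/2}=\frac12\sum_kt^k|\zeta_k|^2$ and $t<1$. So Lemma \ref{skew:lem} gives, for real $f$ and any fixed $C_1$,
\begin{equation}\label{moment}
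\mathbb{E}\,e^{C_1|\varphi|}\,\|\Gamma(e^{\varphi+f}P_\pm e^{-\varphi-f})\|\leq Ce^{C\|f\|_{1/2}^2}.
\end{equation}

\emph{Step 3: $W$ hardly moves $\mu$.} Apply Step 1 to the phase of $W_\pm$ alone, with $a=0$ and windows so wide that they exceed $1/2$ everywhere. Multipliers commute with each other, so Eq. \eqref{moment} gives
\begin{equation*}
\|\Gamma(e^f)W_\pm\Gamma(e^{-f})\|\leq\exp\bigl(C\log^2D+C\|f\|^2_{1/2}\bigr).
\end{equation*}
Let $\dG(f)$ be $\pm cR$ times one real coordinate of $\mu_\pm$. Chernoff's bound then shows that $\|(1-\chi_{a,4R})W\chi_{a,R}\|\leq e^{-c'R^2}$. Since $\|\Gamma(\Sigma)\|\leq2^{D/2}$, we may replace $G\chi_{a,R}$ by $\Gamma(\Sigma)e^{i\Theta}\chi_{a,4R}W\chi_{a,R}$.

\emph{Step 4.} Insert Steps 1 and 2, and discard the exceptional terms of Step 1. What remains is a superposition of operators $\Gamma(\tilde V)$. Up to the rank one term mentioned above,
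\begin{equation*}
\tilde V=\Sigma\bigoplus_\pm e^{i\vartheta_\pm'}\,e^{\varphi_\pm}P_a^\pm e^{-\varphi_\pm}\,g_\pm e^{i\vartheta''_\pm}.
\end{equation*}
Let $V$ be as in the statement, with $\vartheta_\pm=\vartheta'_\pm+\vartheta''_\pm$. By Lemma \ref{skew:lem}, $\tilde V-V=\sum_is_i|f_i\rangle\langle f_i'|$ with unit vectors and
\begin{equation*}
\prod_i(1+100s_i)\leq e^{CR}\prod_\pm e^{C|\varphi_\pm|}\|\Gamma(e^{\varphi_\pm}P_\pm e^{-\varphi_\pm})\| .
\end{equation*}
Expand $\Gamma(\tilde V)$ by Eq. \eqref{expand} and take the expectation with the aid of Eq. \eqref{moment}.
\end{proof}

\section{Entropy of rapidity bands}\label{sec5}
In this section we show that the entropy carried by a set of rapidities cannot drop much when blocks are joined.

Until the end of Section \ref{sec9} we replace $\omega$ by its average over the gauge group $e^{i\theta N}$. This commutes with the dynamics, does not affect gauge-invariant observables, and changes the entropy of $L$ sites by $O(\log L)$. All density matrices then commute with $N$. Constants may depend on $t$, $E$ and $\rho$. We put
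\begin{equation*}
S(L)=S(\omega_{[0,L)}),\qquad\Omega_L=U\omega_{[0,L)}U^*,\qquad S_A(L)=S_{1_A}(\Omega_L)\quad(A\subset\mathbb{T}).
\end{equation*}

\begin{proposition}[Band Entropy]\label{band:prp}
Let $M\geq2$, and let $A$ be a union of $n_A$ arcs of length at most $M/\ell$. Then for $L=2^i\ell$
\begin{equation*}
\frac{S_A(L)}{L}\geq\frac{S_A(\ell)}{\ell}-\frac{Cn_A\log^2M}{\ell}-o(1),
\end{equation*}
where $o(1)\to0$ as $\ell\to\infty$ with $M$ fixed, uniformly in $A$ and $i$.
\end{proposition}

\begin{proof}
Join two blocks of length $L=2^i\ell$. Fix the total particle number $N$ and put $D=N+2L$. Let $\psi$ purify the corresponding component of $\omega_{[0,2L)}$, and let $\Psi=(U\otimes U)\psi$ and $\Phi=U\psi$.

We first bound the cost of $G'=\Gamma(B)G$ with respect to $\sx=1_A\oplus1_A$ and $\sy=1_A$, in the sense of Appendix \ref{appA}. Sum Proposition \ref{glue:prp}, with $R=D^{0.6}$, over a grid of windows and over $n_\pm$. All multipliers commute with $1_A$. The Fourier coefficients of $u_{a_--a_+}$ are bounded by $e^{CD-c|k|}$. Hence in $BP_a^\pm$ the half-line may be replaced by an interval of length $O(D)$, at the price $O(1)$ in trace norm. Lemma \ref{tf:lem} now gives $\|[1_A,BP^\pm_a]\|_1\leq Cn_A\log(2+MD/\ell)$. By Lemma \ref{cost:lem}, $G'$ has cost at most $e^{Z}$ up to a negligible operator, where
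\begin{equation*}
Z=Cn_A\log(2+MD/\ell)+CD^{0.6}.
\end{equation*}

Let $\ve=2^{-i}/M$ and $X=G'\pi_j(G'^*G')$ with $j=\lceil C\log(1/\ve)\rceil$. This is a contraction of cost at most $e^{CjZ}$. The operator $W$ preserves the space of states supported in the two blocks. So confinement gives $\|X\Psi-\Phi\|\leq\ve^2$, and therefore $\|X^*\Phi-\Psi\|\leq C\ve$. By Lemmas \ref{compare:lem} and \ref{tf:lem},
\begin{equation*}
S_{\sx}(\Psi)\leq S_\sy(\Phi)+CjZ+C\ve n_A(1+MD/\ell).
\end{equation*}
The error is concave in $D$, and mixing the sectors costs $O(\log L)$. For the mixed state, monotonicity of the mutual information bounds $S_\sx$ from below by $2S_A(L)-(2S(L)-S(2L))$. We obtain
\begin{equation*}
\frac{S_A(2L)}{2L}\geq\frac{S_A(L)}L-\Bigl(\frac{S(L)}L-\frac{S(2L)}{2L}\Bigr)-\frac{Cn_A(i+\log M)^2}{2^i\ell}-\frac{C(i+\log M)}{L^{0.4}} .
\end{equation*}
Now sum over $i$. The second term telescopes to at most $S(\ell)/\ell-s(\omega)$.
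\end{proof}

\section{Macroscopic intervals}\label{sec6}
Here we show that an interval of length proportional to $L$ corresponds to a strip in the fermionic phase space, also at times proportional to $L$. From now on $\omega$ is ergodic. Then $N/L\to d$ in mean on $[0,L)$, and we discard the sectors with $N>(d+1)L$. This changes states by $o(1)$ and entropies by $o(L)$, and it allows us to take $D=CL$.

\subsection{Strips}
For a smooth real function $Y$ let $P[Y]=uP_{[0,\infty)}u^{-1}$, where $u=z^{\lfloor L\int Y\rfloor}e^{iL\vartheta}$ and $\vartheta'=Y-\int Y$. This projection quantizes the region $y>Y(\xi)$, see Lemma \ref{symbol:lem}. For a measure $\mm$ on $\mathbb{T}$ put $Y_\mm=\frac12(K*\mm-\mm(\mathbb{T}))$.

Suppose that $x=sL$, and that $n_\pm$ and $a_\pm$ are within $R$ of $L$ times the corresponding moments of measures $\mm_\pm$. Differentiating the phase in the definition of $P_a^+$ and using Lemma \ref{skew:lem}, we find
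\begin{equation}\label{curve}
\|P_a^+-P[Y]\|_1\leq CR,\qquad Y=s+K*\mm_--Y_{\mm_-+\mm_+}.
\end{equation}

Consider density matrices $\sigma_L$ on $\mathcal{F}_{[-CL,CL]}$ that commute with $N$ and satisfy $N\leq CL$. We say that an interval $J$ has \emph{rapidity measure} $\mm$ if $Q_k(J)/L\to\int z^k\mathrm{d}\mm$ in mean square for each $k$.

\begin{proposition}[Intervals and Strips]\label{strip:prp}
Let $J=[s_1L,s_2L)$. Suppose that the part to the left of $J$, the interval $J$ itself, and the part to the right of $J$ have rapidity measures $\mm_0,\mm_1,\mm_2$, with sum $\mm$. Put
\begin{equation*}
Y_1=s_1+K*\mm_0-Y_\mm,\qquad Y_2=s_2+K*(\mm_0+\mm_1)-Y_\mm .
\end{equation*}
Let $\Pi$ be a projection with $\|\Pi-(P[Y_1]-P[Y_2])\|_1=o(L)$, and let $\Phi$ purify $U\sigma_LU^*$.
\begin{itemize}
\item[i)] One has $S_\Pi(\Phi)\leq S((\sigma_L)_J)+o(L)$.
\item[ii)] Let $\mathcal{G}$ be a set of real trigonometric polynomials with $\|f\|_\infty\leq1$ and degree at most $\delta L$. Suppose that in the state $U(\sigma_L)_JU^*$, with probability tending to one, $|\dG(f)-L\int f\mathrm{d}\mm_1|\leq\ve L$ for all $f\in\mathcal{G}$. Then for each $\ve'>0$ and large $L$ there is a vector $\Phi'$ with $\|\Phi'-\Phi\|\leq\ve'$ such that
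\begin{equation*}
\log\|\Gamma(e^\sy)\Phi'\|\leq L\int f\mathrm{d}\mm_1+\ve L+C_{\ve'}\bigl(\delta L+\|\sy-\Pi f\Pi\|_1\bigr)+o(L)
\end{equation*}
for all $f\in\mathcal{G}$ and all Hermitian contractions $\sy$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider first a single cut, with rapidity measures $\mm_\pm$ on the two sides. Let $\Psi\in\Lambda\otimes\Lambda$ be the transformed purified state, and let $a$ be the reference point defined by $L\mm_\pm$. Let $\chi$ be $\chi_{a,R}$ restricted to the sectors with $|n_\pm-L\mm_\pm(\mathbb{T})|\leq R$. By locality we can choose $R=o(L)$ such that $\chi W^i\Psi-W^i\Psi\to0$ for each fixed $i$. Hence $X=G\chi\,\pi_j(\chi W^2\chi)$ is a contraction with $\|X\Psi-G_0\Psi\|\leq e^{-cj}+o(1)$.

Let $V_0=\Sigma(P[Y]g_+\oplus(1-P[Y])g_-)$, with $Y$ as in Eq. \eqref{curve} and $n_-=\lfloor L\mm_-(\mathbb{T})\rfloor$. Let $\sx=\sx_+\oplus\sx_-$ and $\sy$ be Hermitian contractions, where $\sx_+$ is a multiplication operator and $\|[\sx_-,e^{i\vartheta}]\|_1\leq C|\vartheta|$ for the functions $\vartheta$ of Proposition \ref{glue:prp}. That proposition and Lemma \ref{cost:lem} give
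\begin{equation}\label{intertwine}
\log\|\Gamma(e^\sy)X\Gamma(e^{-\sx})\|\leq C_j\|\sy V_0-V_0\sx\|_1+o(L).
\end{equation}
If $\sx$ and $\sy$ are projections, the logarithm of the cost of $X$ obeys the same bound, up to a negligible operator.

Now join $J$ to the left part. Take $\sx=f\oplus0$ and $\sy=P'fP'$, where $P'=P[s_1+K*\mm_0-Y_{\mm_0+\mm_1}]$. Then $\|\sy V_0-V_0\sx\|_1\leq\|[f,P']\|_1\leq C\deg f$.

Next join the result to the right part, and take $\sx=0\oplus P'fP'$. We have $g_-P'g_-^{-1}=P[Y_1]$ up to $o(L)$ in trace norm. Moreover $\|(1-P[Y_1])P[Y_2]\|_1=O(1)$, because $Y_2>Y_1$. It follows that
\begin{equation*}
\|\sy V_0-V_0\sx\|_1\leq C\deg f+\|\sy-\Pi f\Pi\|_1+o(L).
\end{equation*}

For i), take $f=1$ and $\sy=\Pi$, apply Lemma \ref{compare:lem} to the composite of the two contractions, and let $j\to\infty$ after $L$. For ii), project the input vector on the event in the hypothesis, let $\Phi'$ be its image under the composite, and use Eq. \eqref{intertwine} twice.
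\end{proof}

\subsection{Time zero}
In $\omega_{[0,L)}$ the interval $J=[s_1L,s_2L)$ has rapidity measure $(s_2-s_1)\rho$, by locality and the ergodic theorem. Thus $Y_i=s_i\rho_s-Y_\rho$. These strips become flat in the variable $p$. Indeed, let $\vartheta'=Y_\rho$ and define the unitary operator
\begin{equation*}
(TF)(\xi)=e^{-iL\vartheta(\xi)}\sqrt{p'(\xi)}\,F(p(\xi)).
\end{equation*}
A smooth change of variable alters the projection $P_{[0,\infty)}$ by an operator with smooth kernel. So we may take
\begin{equation*}
\Pi_J=TP_{[s_1n,s_2n)}T^*,\qquad n=\lfloor(1+d)L\rfloor .
\end{equation*}
We write $\Pi$ for the strip of the whole block.

\begin{corollary}\label{zero:cor}
The following hold in the state $\Omega_L$.
\begin{itemize}
\item[i)] The root density is a function with $0\leq\nu\leq1$, and $\dG(1-\Pi)$ has mean $o(L)$.
\item[ii)] $S_\Pi=Ls(\omega)+o(L)$. For a fixed partition of the block into macroscopic intervals $J_b$, one has $\sum_bS_{\Pi_{J_b}}-S_\Pi=o(L)$.
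\item[iii)] Let $X$ be a Hermitian operator as in Lemma \ref{symbol:lem}. Then $\dG(X)/L$ converges in probability to the integral of $\nu(\xi)$ times the symbol of $X$ over the region $0\leq y+Y_\rho\leq\rho_s$.
\end{itemize}
\end{corollary}
\begin{proof}
Proposition \ref{strip:prp} ii) with $\mathcal{G}=\{\pm f\}$ shows that $\dG(\Pi_Jf\Pi_J)/L\to(s_2-s_1)\int f\mathrm{d}\rho$ in probability. For $f\geq0$ the left-hand side is at most $\operatorname{Tr}(\Pi_Jf\Pi_J)/L$, which tends to $(s_2-s_1)\int f\rho_s$. This and the case $f=1$ give i).

By Lemma \ref{compare:lem} iii) we have $S_{1-\Pi}=o(L)$, so that $S_\Pi=S(L)+o(L)$. Then ii) follows from Proposition \ref{strip:prp} i) and subadditivity.

For iii), the commutator $[X,\Pi]$ has trace norm $o(L)$, and the part of $X$ outside $\Pi$ contributes at most $\|X\|\dG(1-\Pi)$. Finally, $\Pi X\Pi$ can be approximated to any accuracy $\ve L$ in trace norm by sums $\sum_b\Pi_{J_b}f_b\Pi_{J_b}$.
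\end{proof}

\subsection{Macroscopic times}
Place the block in the vacuum and evolve it for a time $\tau$, with $\tau/L\to\kappa$. By the Lieb-Robinson bound it stays inside $[-CL,CL]$ up to an exponentially small error, which we ignore.

\begin{proposition}[Transport]\label{transport:prp}
Let $\kappa\|v\|_\infty<s_1<s_2<1-\kappa\|v\|_\infty$, and let $\Pi'$ be a projection within trace distance $o(L)$ of
\begin{equation*}
P[\rho_s(s_1-\kappa v)-Y_\rho]-P[\rho_s(s_2-\kappa v)-Y_\rho].
\end{equation*}
Then the entropy of $[s_1L,s_2L)$ at time $\tau$ is at least $S_{\Pi'}(\Omega_L)-o(L)$.
\end{proposition}

\begin{proof}
Cut at $sL$, with $s=s_1$ or $s_2$, and let $\Psi$ be the transformed purified state at time $\tau$. We show that the left part has rapidity measure $\rho\,(s-\kappa v)$.

In the state $W\Psi/\|W\Psi\|$, consider the joint law of the two empirical measures $L^{-1}\sum_i\delta_{\xi_i}$. Let $(\mm_+,\mm_-)$ lie in the support of a subsequential limit of this law. By locality and conservation of the charges, $\mm_++\mm_-=\rho$. Define $\chi$ from $\mm_\pm$ as in the previous proof, now with $R=\ve L$. Then
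\begin{equation*}
\langle G_0\Psi,G\chi W\Psi\rangle=\langle W\Psi,\chi W\Psi\rangle
\end{equation*}
stays away from zero along the subsequence.

Let $f$ be a real trigonometric polynomial with $\|f\|_\infty\leq1$. Put $\sx=0\oplus f$ and $\sy=(1-P[Y])f(1-P[Y])$, with $Y$ from Eq. \eqref{curve}. Proposition \ref{glue:prp} and Lemma \ref{cost:lem} give $\|\Gamma(e^{\pm\sy})G\chi\,\Gamma(e^{\mp\sx})\|\leq e^{C_f\ve L}$, and the same with a slightly wider window in place of $\chi$. The wider window acts as the identity on $\chi W\Psi$, up to a negligible error, and $\|\Gamma(e^{\pm\sx})\chi\|\leq\exp(\pm L\int f\mathrm{d}\mm_-+C_f\ve L)$. So, up to an exponentially small vector, $G\chi W\Psi$ lies in the spectral subspace where $|\dG(\sy)/L-\int f\mathrm{d}\mm_-|\leq C'_f\ve$.

On the other hand, $G_0\Psi$ purifies $\Gamma(e^{-i\tau E})\Omega_L\Gamma(e^{i\tau E})$, and $e^{i\tau E}P[Y]e^{-i\tau E}=P[Y+\kappa E']$ up to $o(L)$. So Corollary \ref{zero:cor} iii) gives the limit of $\dG(\sy)/L$ in this vector. Comparing the two values and letting $\ve\to0$, we see that $\mm_-$ has the density
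\begin{equation}\label{fixed}
\mm_-=\nu\cdot\min\bigl(\rho_s,\ (s+K*\mm_-+\kappa E')_+\bigr).
\end{equation}
The right-hand side is a contraction in $L^1$, because $\nu\leq1$, $\nu\not\equiv1$ and $K>0$ imply $\|K*\nu\|_\infty<1$. By Eq. \eqref{velocity}, its fixed point is $\rho\,(s-\kappa v)$.

By locality the same concentration holds in $\Psi$. The claim now follows from Proposition \ref{strip:prp} i), since for this measure $Y+\kappa E'=\rho_s(s-\kappa v)-Y_\rho$.
\end{proof}

\section{Local law for the rapidities}\label{sec7}
The ergodic theorem controls $\dG(f)$ for a fixed test function. In this section we reach test functions that vary on the scale of the spacing between rapidities.

\begin{proposition}[Local Law]\label{law:prp}
For every $\ve>0$ there is a $\delta>0$ with the following property. In the state $\Omega_L$, with probability tending to one,
\begin{equation*}
\Bigl|\dG(f)-L\int f\rho\Bigr|\leq\ve L
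\end{equation*}
for all real trigonometric polynomials $f$ with $\|f\|_\infty\leq1$ and degree at most $\delta L$.
\end{proposition}

The proof compares $\omega$ with a product state, for which exponential moments can be estimated. For a real trigonometric polynomial $f$ with $\|f\|_\infty\leq1/6$, put $Z(\psi)=\langle U\psi,\Gamma(1+f)U\psi\rangle$.

\begin{lemma}\label{product:lem}
Let $\psi_\pm$ be unit vectors on adjacent intervals. Suppose that they have definite particle numbers, and definite occupations of the two sites next to the cut. If $D$ is the total length plus the total particle number, then
\begin{equation*}
Z(\psi_+\otimes\psi_-)\leq\exp\Bigl(CD^{0.6}+C\sum_{1\leq k\leq CD}k|f_k|^2\Bigr)Z(\psi_+)Z(\psi_-).
\end{equation*}
\end{lemma}
\begin{proof}
By confinement we may replace $f$ by its de la Vall\'ee-Poussin mean of order $CD$. Put $e^{2\phi}=1+f$, so that $\|\phi\|_{1/2}\leq C\|f\|_{1/2}$. On $U\psi_+\otimes U\psi_-$ the operator $W$ is a scalar. So we may apply Proposition \ref{glue:prp}, summed over windows with $R=D^{0.6}$.

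Split each annihilation operator into its two components, and commute $\Gamma(e^\phi)$ past the creation and annihilation operators. The factor $100^j$ absorbs the loss. We are left with vectors of the form
\begin{equation*}
\Gamma(e^\phi P_a^+e^{-\phi})\Phi_+\wedge\Gamma(e^\phi P_a^-e^{-\phi})\Phi_-,\qquad\|\Phi_\pm\|\leq CZ(\psi_\pm)^{1/2},
\end{equation*}
where $\Phi_\pm$ have definite particle numbers. By Lemmas \ref{skew:lem} and \ref{wedge:lem}, such a vector has norm at most $e^{C\|\phi\|^2_{1/2}}\|\Phi_+\|\|\Phi_-\|$.
\end{proof}

\subsection*{Proof of Proposition \ref{law:prp}}
Divide $[0,L)$ into blocks of length $r$. Dephase the state of each block with respect to the occupations of its two end sites, and let $\sigma$ be the product of the resulting states. The relative entropy of $\omega_{[0,L)}$ with respect to $\sigma$ is at most $\ve_rL+o(L)$, where $\ve_r\to0$ as $r\to\infty$.

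Call a block heavy if it holds more than $n_*$ particles. Let $\mathcal{T}$ be the projection on the event that $N\leq(d+1)L$ and that the heavy blocks hold at most $c_1\ve^2L$ particles in total, where $c_1$ is a small constant. By Markov's inequality, $\omega(\mathcal{T})\geq1-1/r$ if $n_*$ and $L$ are large.

Write $f=f^{\mathrm{lo}}+f^{\mathrm{hi}}$, where $f^{\mathrm{lo}}$ is the de la Vall\'ee-Poussin mean of order $k_0$. Then $\|f^{\mathrm{hi}}\|_\infty\leq4$, and $f^{\mathrm{hi}}$ has no frequencies $|k|\leq k_0$. The ergodic theorem takes care of $f^{\mathrm{lo}}$, uniformly in $f$. Since $\rho\in L^1$, the integral $\int f^{\mathrm{hi}}\rho$ is uniformly small for large $k_0$. It remains to bound $\dG(f^{\mathrm{hi}})$.

The operator $\mathcal{T}\sigma\mathcal{T}$ is a mixture of product vectors $\psi=\bigotimes_b\psi_b$, in which each $\psi_b$ has definite particle number and definite end occupations. Define $Z$ with the function $sf^{\mathrm{hi}}$, $|s|\leq1/24$. For a heavy block we have $Z(\psi_b)\leq2^{N_b}$. For the other blocks, confinement gives $Z(\psi_b)\leq2$ once $k_0$ is large.

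Give each interval the weight length plus particle number, and repeatedly merge the adjacent pair of least total weight. When a merge of weight at least $k$ first occurs, all adjacent pairs have weight at least $k$. So there are at most $CL/k$ such merges. Adding up the errors in Lemma \ref{product:lem} and using Parseval's identity, we get
\begin{equation*}
\log Z(\psi)\leq CL\bigl(r^{-0.4}+s^2+c_1\ve^2\bigr).
\end{equation*}
Also $\log\Gamma(1+sf^{\mathrm{hi}})\geq s\,\dG(f^{\mathrm{hi}})-Cs^2N$. Take $s=\pm c\ve$. For large $r$, the event $|\dG(f^{\mathrm{hi}})|\geq\ve L/4$ then has weight at most $e^{-c_2\ve^2L}$ in $\mathcal{T}\sigma\mathcal{T}$, where $c_2$ does not depend on $r$.

The admissible $f$ have a $c\ve$-net of cardinality $(C/\ve)^{2\delta L+1}$ in the supremum norm. Choose $\delta$ so small that this is less than $e^{c_2\ve^2L/2}$. Let $\mathcal{B}$ be the projection on the event that $|\dG(f^{\mathrm{hi}})|\geq\ve L/2$ for some admissible $f$. Then $\sigma(\mathcal{T}\mathcal{B}\mathcal{T})\leq e^{-c_2\ve^2L/2}$. Monotonicity of the relative entropy gives $\omega(\mathcal{T}\mathcal{B}\mathcal{T})\leq2\ve_r/(c_2\ve^2)+o(1)$. Since $\delta$ does not depend on $r$, we may let $r\to\infty$ after $L$. \qed

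\section{Narrow bands}\label{sec8}
In this section we prove that narrow bands of velocities carry almost maximal entropy. Regard $v$ as a function of $p$. Over an interval of regular values, $v$ has finitely many analytic inverse branches $p_j$. Call a compact interval of regular values \emph{good} if $|p_j'|\neq|p_{j'}'|$ on it whenever $j\neq j'$.

\begin{proposition}[Narrow Bands]\label{narrow:prp}
Let $\mathcal{J}$ be a finite disjoint union of good intervals, and let $\ve>0$. There exist $\eta>0$ and $\ell$ such that, with $A(w)=v^{-1}[w,w+\eta)$,
\begin{equation*}
\sum_{w\in w_0+\eta\mathbb{Z}}S_{A(w)}(L)\geq L\Bigl(\int_{v\in\mathcal{J}}\rho_sh(\nu)-\ve\Bigr)
\end{equation*}
for all real $w_0$ and all $L=2^i\ell$.
\end{proposition}

We use parameters $M,M_1,m,n_1,n_2,\ell$. They are chosen in this order, each sufficiently large in terms of the previous ones. The symbol $\ve_*$ denotes any quantity that, for fixed $M$, can be made arbitrarily small by these choices, uniformly in $w_0$. It suffices to treat one good interval, as the parameters can be chosen in common.

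Conjugate by $T$, and write $\Omega$ for the resulting form of $\Omega_\ell$. It lives essentially on the sites $I=[0,n)$, where $n=\lfloor(1+d)\ell\rfloor$. Arcs and integrals now refer to the variable $p$. Put $\eta=M/n$.

\subsection{Occupation of phase space cells}
Let $J\subset I$ be a macroscopic interval with $|J|$ sites. For any family of disjoint arcs $\sa$ of length $2\pi M_1/n$ we claim that
\begin{equation}\label{cells}
\sum_\sa\Omega\Bigl(\Bigl|\dG(1_\sa P_J1_\sa)-|J|\int_\sa\nu\Bigr|\Bigr)\leq\ve_*n .
\end{equation}
The operators in the sum commute. For each choice of signs put $\sy=\sum_\sa\pm1_\sa P_J1_\sa$, and let $f$ be the Fej\'er mean in $\xi$ of $\sum_\sa\pm1_\sa$, of degree $\ell/\sqrt{M_1}$. The $L^2$ distance between these two functions is $O(M_1^{-1/4})$. Hence Lemma \ref{tf:lem} gives $\|\sy-P_JfP_J\|_1\leq CnM_1^{-1/4}$. Apply Proposition \ref{law:prp} and Proposition \ref{strip:prp} ii), and take a union bound over the at most $2^{n/M_1}$ choices of signs. This proves Eq. \eqref{cells}.

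\subsection{Choice of modes}
Number the intervals $[w,w+\eta)\subset\mathcal{J}$, $w\in w_0+\eta\mathbb{Z}$, consecutively by an index $i$, and call them \emph{classes}. Class $i$ corresponds to arcs $A_{ij}$, one for each branch. The arc $A_{ij}$ contains $M_{ij}\asymp M$ points of the grid $2\pi\mathbb{Z}/n$. Let $p_{ij}$ be the first of them, and let $\nu_{ij}$ be the mean of $\nu$ over the arc.

Let $e_p$ be the normalized plane wave on $I$ with momentum $p$. Divide $I$ into $m$ equal boxes $b=0,\dots,m-1$, ignoring $O(m)$ leftover sites. Let $f_{ijb}$ be the normalized restriction of $e_{p_{ij}}$ to box $b$, and put
\begin{equation*}
e_{ij\alpha}=m^{-1/2}\sum_be^{-2\pi\mathrm{i}\alpha b/m}f_{ijb}.
\end{equation*}
This vector differs from $e_{p_{ij}+2\pi\alpha/n}$ by $O((1+|\alpha|)/m)$.

Sort the classes into $n_1$ families according to $i\bmod n_1$. Within one family and one box, the Gram matrix of the $f_{ijb}$ is within $O(m/n_1)$ of the identity in norm, by Hilbert's inequality \cite{MV}. We orthonormalize these vectors symmetrically, which moves each of them by $\ve_*$.

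Next color the classes independently and uniformly with $n_2$ colors. This splits them into $n_1n_2$ sets $\mathcal{C}$, each with a single family and color. Define
\begin{equation*}
X_{ib}=\operatorname{span}_jf_{ijb},\qquad X_i=\bigoplus_bX_{ib},\qquad \sE_i=\bigoplus_{i'<i,\ i'\in\mathcal{C}}X_{i'}\quad(i\in\mathcal{C}).
\end{equation*}
Below, ``on average'' refers to the class $i$ and the coloring. We write $S(X|\sE)=S_{X\oplus \sE}-S_\sE$.

\subsection{Parity symmetry}
Let $\mathcal{D}$ be the average over conjugations by the parity operators of the $m$ spaces $X_{ib}$. We claim that, on average,
\begin{equation}\label{parity}
\|\Omega-\mathcal{D}\Omega\|_1\leq\ve_*\qquad\text{on}\ X_i\oplus \sE_i .
\end{equation}

We first treat a single $X_{ib}$. Let $a$ be an odd Hermitian monomial in its Majorana operators, and fix the colors of the other classes. The $n_2$ possible spaces $\sE_i$ are mutually orthogonal. If $F_1,\dots,F_{n_2}$ are odd Hermitian contractions on them, the operators $\mathrm{i}aF_k$ anticommute. Hence $\sum_k|\Omega(aF_k)|^2\leq1$. So on $X_{ib}\oplus\sE_i$ the two states in Eq. \eqref{parity} differ by $O(n_2^{-1/2})$ on average. By the Alicki-Fannes inequality, their values of $S(X_{ib}|\sE_i)$ differ by $\ve_*$.

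The relative entropy of $\Omega$ with respect to $\mathcal{D}\Omega$ on $X_i\oplus\sE_i$ equals $S(X_i|\sE_i)_{\mathcal{D}\Omega}-S(X_i|\sE_i)_\Omega$. By strong subadditivity and the preceding paragraph, it is on average at most $\ve_*$ plus
\begin{equation*}
\sum_bS(X_{ib}|\sE_i)_\Omega-S(X_i|\sE_i)_\Omega .
\end{equation*}
Sum this expression over $i\in\mathcal{C}$. By the chain rule and strong subadditivity, the sum is at most the total correlation between the $m$ boxes. That is $o(n)$, by Corollary \ref{zero:cor} ii). There are of the order of $n/M$ classes, so Pinsker's inequality gives Eq. \eqref{parity}.

\subsection{Averages of pairs}
Let $Y_i$ be the span of the $e_{ij\alpha}$ with $0\leq\alpha<M_{ij}$. Let $\gamma_i$ be the product state on $Y_i$ in which $e_{ij\alpha}$ is occupied with probability $\nu_{ij}$. Let $a$ and $a'$ be creation or annihilation operators of two such modes, and put $\mathsf{B}=\mathcal{D}(aa')$. This is an average of $m$ bilinear terms, one for each box. We claim that, on average,
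\begin{equation}\label{pairs}
\Omega\bigl(|\mathsf{B}-\gamma_i(aa')|^2\bigr)\leq\ve_* .
\end{equation}

Suppose first that both modes lie on the same branch $j$. If $a$ and $a'$ both create or both annihilate, then $\mathsf{B}=0$. Otherwise we may assume that $aa'=c^*(e_{ij\alpha})c(e_{ij\alpha'})$. Then $\mathsf{B}$ depends only on $\alpha-\alpha'$, so that $\mathsf{B}=\mathcal{D}(O)$ with
\begin{equation*}
O=\frac1{M_1}\sum_{0\leq k<M_1}c^*(e_{ij,\alpha+k})\,c(e_{ij,\alpha'+k}).
\end{equation*}
By the Kadison-Schwarz inequality and Eq. \eqref{parity}, it suffices to prove Eq. \eqref{pairs} for $O$. By Lemma \ref{tf:lem}, $O$ is within $\ve_*$ in norm of $M_1^{-1}\dG(1_\sa\theta P_I1_\sa)$. Here $\sa$ is an arc of length $2\pi M_1/n$ adjacent to or overlapping $A_{ij}$, and $\theta$ multiplies site $y$ by $e^{-2\pi\mathrm{i}(\alpha-\alpha')y/n}$. Approximate $\theta$ by a step function. The arcs $\sa$ fall into $O(M_1/M)$ families of disjoint arcs, to each of which we apply Eq. \eqref{cells}. It follows that $O$ is on average close to $\delta_{\alpha\alpha'}$ times the mean of $\nu$ over $\sa$. By Lebesgue's theorem, this mean is on average close to $\nu_{ij}$.

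Now suppose that the modes lie on branches $j\neq j'$, so that $\gamma_i(aa')=0$. Consider $M_1$ consecutive classes $i=i_0+k$. We have $n(p_{ij}-p_{i_0j})=kMp_j'+O(1)$. Within a box, $f_{ijb}$ therefore equals $f_{i_0jb}$ up to a phase and an error $\ve_*$. Consequently
\begin{equation*}
\mathsf{B}=\frac1m\sum_be^{\mathrm{i}\lambda_kb/m}O_b+\ve_*,\qquad\lambda_k=kM(\pm p_j'\pm p_{j'}')+O(1),
\end{equation*}
with contractions $O_b$ that do not depend on $k$. Since $\mathcal{J}$ is good and $M$ is large, the $\lambda_k$ are $1$-separated. The mean of $\mathsf{B}^*\mathsf{B}$ over $k$ has norm at most
\begin{equation*}
\frac1{m^2}\sum_{b,b'}\Bigl|\frac1{M_1}\sum_ke^{\mathrm{i}\lambda_k(b-b')/m}\Bigr|+\ve_*\leq CM_1^{-1/2}+\ve_*,
\end{equation*}
again by Hilbert's inequality. This proves Eq. \eqref{pairs}.

\subsection{Proof of Proposition \ref{narrow:prp}}
Let $a$ be a monomial in the modes of $Y_i$, and expand it over the boxes. The average $\mathcal{D}$ removes all terms in which some box occurs an odd number of times. Those in which a box occurs at least four times contribute $O_M(1/m)$. Thus, up to $O_M(1/m)$, the operator $\mathcal{D}(a)$ is given by Wick's formula with the operators $\mathsf{B}$ as contractions. These are bounded and commute with all operators on $\sE_i$.

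By Eqs. \eqref{parity} and \eqref{pairs}, the state on $Y_i\oplus\sE_i$ is therefore on average within $\ve_*$ of the product of $\gamma_i$ with the state on $\sE_i$. Put $Y_\mathcal{C}=\bigoplus_{i\in\mathcal{C}}Y_i$. The Alicki-Fannes inequality and strong subadditivity show that, for some coloring,
\begin{equation}\label{Ybound}
\sum_\mathcal{C}S_{Y_\mathcal{C}}\geq\sum_iS(Y_i|\sE_i)\geq\sum_{i,j}M_{ij}h(\nu_{ij})-\ve_*n\geq n\int_{v\in\mathcal{J}}h(\nu)-\frac{Cn}{M}-\ve_*n .
\end{equation}

Let $A$ be the union of the $n_A$ arcs belonging to $\mathcal{C}$, and let $P^0$ project on the $e_p$ with $p$ a grid point of $A$. The projection on $Y_\mathcal{C}$ is within $\ve_*n_A$ of $P^0$ in trace norm. By Lemma \ref{tf:lem}, the projection $P'$ on the range of $1_AP^0$ is within $Cn_AM^{2/3}$ of $P^0$. The same lemma and Corollary \ref{zero:cor} i) show that $\dG(1_A-P')$ has mean at most $Cn_AM^{2/3}+o(n)$. By Lemma \ref{compare:lem} and the triangle inequality for entropy,
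\begin{equation*}
S_A(\ell)\geq S_{P'}-S_{1_A-P'}-o(n)\geq S_{Y_\mathcal{C}}-Cn_AM^{5/6}-o(n).
\end{equation*}

Proposition \ref{band:prp} transfers this bound to $L=2^i\ell$. By subadditivity, $S_A(L)$ is at most the sum of the $S_{A(w)}(L)$ over the classes in $\mathcal{C}$. Now sum over $\mathcal{C}$, using $\sum_\mathcal{C}n_A\leq Cn/M$ and Eq. \eqref{Ybound}. The total error per site is $O(M^{-1/6})+\ve_*$. Finally, $(1+d)\,\mathrm{d}p=\rho_s\,\mathrm{d}\xi$. \qed

\section{Long-time limit}\label{sec9}
We now complete the proof of Theorem \ref{entropy:thm}, starting with the upper bound.

\begin{proposition}[Yang-Yang Bound]\label{upper:prp}
For every state $\omega'$, the root density $\rho'$ is a function with $0\leq\rho'\leq\rho_s'$, and for every continuous real function $\se$
\begin{equation}\label{upper}
s(\omega')\leq\int\se\rho'+\int\rho'_s\log(1+e^{-\se}).
\end{equation}
In particular, $s(\omega')\leq\sYY(\rho')$.
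\end{proposition}
\begin{proof}
Let $\omega'$ be ergodic. Gibbs' inequality bounds $S_\Pi(\Omega_L)$ by the mean of $\dG(\Pi\se\Pi)$ plus the trace of $\log(1+e^{-\Pi\se\Pi})$ over the range of $\Pi$. Corollary \ref{zero:cor} and Lemma \ref{symbol:lem} then give Eq. \eqref{upper}.

In general, tile the chain with independent copies of $\omega'_{[0,r)}$ and average over translations. The resulting states are ergodic and have mean entropy at least $s(\omega')$. Their root densities converge weakly to $\rho'$ as $r\to\infty$, so both assertions pass to the limit. The infimum over $\se$ in Eq. \eqref{upper} is $\sYY(\rho')$.
\end{proof}

\subsection{Proof of Eq. \eqref{main}}
Suppose that $|p_j'|=|p'_{j'}|$ at infinitely many points of a compact interval of regular values, with $j\neq j'$. By analyticity, $p_{j'}=\pm p_j+\mathrm{const}$ on that interval. By analytic continuation, $v\circ p^{-1}$ is then invariant under a nontrivial isometry. This is excluded by non-resonance. Hence, given $\ve>0$, there is a finite union $\mathcal{J}$ of good intervals with $\int_{v\in\mathcal{J}}\rho_sh(\nu)\geq\sYY(\rho)-\ve$. Take $\eta$ and $\ell$ from Proposition \ref{narrow:prp}.

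For a sequence $\tau\to\infty$ choose $L=2^i\ell$ with $\ve\leq\tau/L\leq2\ve$. Pass to a subsequence along which $\tau/L\to\kappa$. Let $m$ be a large integer and $\lambda=\kappa\eta/m$. Divide $[0,L)$ into intervals $J_b$ of length $\lambda L$, starting at $b\lambda L$; the last one may be shorter.

For $w\in(\eta/m)\mathbb{Z}$, Lemma \ref{symbol:lem} provides projections $Z_{bw}\leq\Pi_{J_b}$ within trace distance $o(L)$ of $\Pi_{J_b}1_{A(w)}$. The part of $1_{A(w)}$ outside $\Pi$ holds $o(L)$ particles. So Lemma \ref{compare:lem} and subadditivity give
\begin{equation}\label{columns}
\sum_bS_{Z_{bw}}\geq S_{A(w)}(L)-o(L).
\end{equation}

For $s\in\lambda\mathbb{Z}$ with $C\kappa\leq s\leq1-C\kappa$, let $\Pi(s)$ be the projection that Proposition \ref{transport:prp} associates with the window $[sL,(s+\kappa\eta)L)$. Its symbol is the indicator of the region where $(y+Y_\rho)/\rho_s+\kappa v\in[s,s+\kappa\eta)$. Hence $\Pi(s)$ is within trace distance $C\lambda L$ of $\bigoplus_bZ_{b,(s-b\lambda)/\kappa}$. By Corollary \ref{zero:cor} ii) and monotonicity of the total correlation,
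\begin{equation*}
S_{\Pi(s)}\geq\sum_bS_{Z_{b,(s-b\lambda)/\kappa}}-C\lambda L-o(L).
\end{equation*}

Sum over the at most $1/\lambda$ values of $s$. Every pair $(b,w)$ with $A(w)\neq\emptyset$ occurs, except when $J_b$ lies within $C'\kappa L$ of an end of the block. Each $\xi$ lies in $m$ of the sets $A(w)$. So the omitted pairs have total rank at most $C\kappa mL$. The values of $w$ form $m$ progressions of step $\eta$. By Eq. \eqref{columns} and Proposition \ref{narrow:prp}, some $s$ therefore satisfies
\begin{equation*}
S_{\Pi(s)}\geq\kappa\eta L\,\bigl(\sYY(\rho)-C\ve-C/m-o(1)\bigr).
\end{equation*}

By Proposition \ref{transport:prp}, the same lower bound holds for the entropy of the window at time $\tau$, in the evolution of the isolated block. By the Lieb-Robinson bound, the state of this window differs from the restriction of $\omega^\tau$ by $O(e^{-cL})$. Both states have mean particle number $O(L)$, so their entropies differ by $o(L)$ \cite{W}.

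Undoing the gauge average costs $O(\log L)$. Finally, $S(\omega^\tau_{[0,r)})/r$ is nonincreasing in $r$, by strong subadditivity. Letting $m\to\infty$ and $\ve\to0$ proves Eq. \eqref{main}. \qed

\subsection{Limit points}
On a finite interval, the density matrices with bounded mean particle number form a compact set, on which the entropy is continuous. So every limit point $\omega'$ of $\omega^\tau$ is a state, and $s(\omega')\geq\sYY(\rho)$.

The $q_k$ with $k\neq0$ are bounded. Hence the root density of $\omega'$ is $\rho-c$ for some constant $c\geq0$. Subtracting a constant does not change the hole density $\rho_s-\rho$, which has integral $1$. At fixed positive hole density, $\rho_sh(\nu)$ is strictly increasing in $\rho$. Thus $c>0$ would give $s(\omega')\leq\sYY(\rho-c)<\sYY(\rho)$, a contradiction. So $c=0$, and Theorem \ref{entropy:thm} follows from Proposition \ref{upper:prp}. \qed

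\section{The generalized Gibbs state}\label{sec10}
In this section we prove Theorem \ref{relax:thm}. Since $\rho$ is regular, $\sw\in C^2$, and so $|\sw|<\infty$. Put $\mathcal{P}(\omega')=s(\omega')-\int\sw\rho'$. This functional is affine. Eq. \eqref{upper} states that
\begin{equation*}
\mathcal{P}(\omega')\leq\mathcal{P}_{\max}:=\int\log(1+e^{-\se}).
\end{equation*}
By Theorem \ref{entropy:thm}, equality holds for every limit point of $\omega^\tau$. It remains to prove that the maximizer is unique. We use the classical domain wall argument for one-dimensional systems.

If there were two maximizers, their midpoint would be a maximizer that is not ergodic. Decompose it according to whether the space average of a suitable local observable lies above or below a threshold. This yields maximizers $\omega_1$ and $\omega_2$ that can be told apart on long intervals, with error probability tending to zero. Consider on $[0,mr)$ the density matrix
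\begin{equation*}
\frac1m\sum_{j=1}^{m}(\omega_1)_{[0,jr)}\otimes(\omega_2)_{[jr,mr)} .
\end{equation*}
Its $m$ components become perfectly distinguishable as $r\to\infty$. So its entropy exceeds their mean entropy by $\log m-o(1)$. Let $\omega'$ be obtained by tiling the chain with this density matrix and averaging over translations.

For adjacent intervals $I$ and $I'$, the operator $Q_k(I\cup I')-Q_k(I)-Q_k(I')$ involves only the $2|k|$ sites nearest to the cut. Each $Q_k(I)$ is a compression of $\dG(z^k)$. So the expectation of this operator is at most twice the mean number of particles on those sites, which is $O(|k|)$. Every cut therefore changes the expectation of $Q(\sw)$ by at most $C|\sw|$. There are two cuts per period, and $S((\omega_i)_I)\geq|I|\,s(\omega_i)$. Hence
\begin{equation*}
\mathcal{P}(\omega')\geq\mathcal{P}_{\max}+\frac{\log m-C|\sw|-o(1)}{mr},
\end{equation*}
with $C$ independent of $m$ and $r$. This is impossible for large $m$ and $r$. \qed

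\appendix

\section{Estimates in fermionic Fock space}\label{appA}
Our fermionic states commute with the particle number. For such states the entropy satisfies strong subadditivity \cite{AM} and the triangle inequality \cite{Mo}. After a Jordan-Wigner transformation, the Alicki-Fannes continuity bound for conditional entropies \cite{W} applies as well. Particle numbers below are at most $D$.

Iterating the identity $\Gamma(V+|f\rangle\langle f'|)=\Gamma(V)+c^*(f)\Gamma(V)c(f')$ gives
\begin{equation}\label{expand}
\Gamma\Bigl(V+\sum_is_i|f_i\rangle\langle f_i'|\Bigr)=\sum_{j\geq0}\ \sum_{i_1<\cdots<i_j}s_{i_1}\cdots s_{i_j}\,c^*(f_{i_1})\cdots c^*(f_{i_j})\Gamma(V)c(f'_{i_j})\cdots c(f'_{i_1}).
\end{equation}

A projection $\sx$ factorizes Fock space into the modes in its range and those in its kernel. Let $X$ be a number-preserving operator, and let $\sx$ and $\sy$ be projections on its input and output one-particle spaces. We say that $X$ has \emph{cost} at most $Z$ if, on the sector under consideration, $X=\int X'\otimes X''$ with respect to these factorizations and $\int\|X'\|\|X''\|\leq Z$. Costs are subadditive, submultiplicative and invariant under taking adjoints. Inserting a creation or annihilation operator of a unit vector costs a factor of at most $2$.

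\begin{lemma}\label{cost:lem}
Let $\|V\|\leq1+C/D$. For projections $\sx$ and $\sy$, the cost of $\Gamma(V)$ is at most $C\exp(C\|\sy V-V\sx\|_1)$. For Hermitian contractions $\sx$ and $\sy$, the same bound holds for $\|\Gamma(e^\sy)\Gamma(V)\Gamma(e^{-\sx})\|$.
\end{lemma}
\begin{proof}
In the first case apply Eq. \eqref{expand} around the block diagonal part of $V$, whose second quantization is a tensor product. In the second case apply it to $e^\sy Ve^{-\sx}$ around $V$, using Duhamel's formula.
\end{proof}

In the next lemma the vectors are unit vectors with a definite particle number, and they satisfy the conclusion of Lemma \ref{confine:lem}. They may involve an auxiliary purifying factor. A mixture of sectors adds $O(\log D)$ to the entropies.

\begin{lemma}\label{compare:lem}
\begin{itemize}
\item[i)] Let $0<\ve<1$. Suppose that $X$ has cost at most $Z$, that $\|X\|\leq1+\ve$, and that $\|X\Phi-\Psi\|\leq\ve$. Then, with $R_0=C(1+\|\sy B\|_1)\leq C'D$,
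\begin{equation*}
S_\sy(\Psi)\leq S_\sx(\Phi)+2\log(Z/\ve)+C(\ve R_0+\log R_0).
\end{equation*}
\item[ii)] $|S_\sx(\Psi)-S_\sy(\Psi)|\leq C\|\sx-\sy\|_1+C\log D$.
\item[iii)] $S_\sy(\Psi)\leq C\bigl(\langle\Psi,\dG(\sy)\Psi\rangle\,(1+\|\sy B\|_1)\bigr)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\theta_\Psi(s)$ be the distance from $\Psi$ to the vectors of Schmidt rank at most $e^s$. If $\lambda_1\geq\lambda_2\geq\cdots$ are the Schmidt weights, then $\int_0^\infty\theta_\Psi^2=\sum_i\lambda_i\log i$. This quantity is at most the entropy. Conversely, the entropy exceeds it by at most $C\log(2+\int\theta_\Psi^2)$, as one sees by comparing with weights proportional to $i^{-1-\delta}$.

We use Maurey's sampling argument: an average of vectors of norm at most $Z$ lies within $Z/\sqrt k$ of an average of $k$ of them. Applied to the image under $X$ of a Schmidt truncation of $\Phi$, it gives
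\begin{equation*}
\theta_\Psi\bigl(s+2\log(Z/\ve)+1\bigr)\leq\theta_\Phi(s)+3\ve .
\end{equation*}
Expand $\Gamma(B)=\Gamma((1-\sy)B+\sy B)$ by Eq. \eqref{expand}. This writes $\Gamma(B)\Psi$ as a sum of product vectors whose norms add up to at most $e^{\|\sy B\|_1}$. Together with confinement, the same sampling argument gives $\int_{R_0}^\infty\theta_\Psi^2\leq1$. Integrating over $s$ proves i).

Part ii) is the case $X=1$, $\ve=1/D$. For iii), let $\gamma$ be the one-particle density matrix compressed by $\sy$. Quasi-free states maximize the entropy, and $h(\nu)\leq C\nu^{3/4}$. So $S_\sy\leq C(\operatorname{Tr}\gamma\,\operatorname{Tr}\gamma^{1/2})^{1/2}$. By confinement, $\operatorname{Tr}\gamma^{1/2}\leq\|\sy B\|_1+C$.
\end{proof}

\begin{lemma}\label{wedge:lem}
Let $\Phi_\pm\in\Lambda(\hh_\pm)$ have definite particle numbers, and let $s_j$ be the cosines of the principal angles between the subspaces $\hh_\pm\subset\hh$. Then $\|\Phi_+\wedge\Phi_-\|\leq e^{C\sum_js_j^2}\|\Phi_+\|\|\Phi_-\|$.
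\end{lemma}
\begin{proof}
Normalize $\Phi_\pm$. Let $a_j$ and $b_j$ annihilate the principal vectors, regarded as modes of $\Lambda(\hh_+\oplus\hh_-)$. The squared norm is the expectation in $\Phi_+\otimes\Phi_-$ of the second quantized Gram matrix. This operator is at most $\prod_j\exp(s_j(a_j^*b_j+b_j^*a_j))$.

In terms of Majorana operators, the latter is a product of commuting factors $\cosh(s_k/2)(1+i\tau_k\gamma_k\gamma_k')$. Here $\tau_k=\tanh(s_k/2)$, and each $s_j$ occurs twice. Expand over subsets $S$ of the indices and apply the Cauchy-Schwarz inequality. It then suffices to bound $\sum_S\tau_S|\langle\gamma_S\rangle|^2$ for a single even state. This sum is the expectation of $\prod_k(1+\tau_k\gamma_k\tilde\gamma_k)$ in two copies of the state. Since $\gamma_k\tilde\gamma_k$ is anti-Hermitian, it is at most $\prod_k(1+\tau_k^2)^{1/2}$.
\end{proof}

\section{One-particle estimates}\label{appB}

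\begin{lemma}\label{skew:lem}
Let $P$ be the projection on a half-line. Then $\|[e^{i\vartheta},P]\|_1\leq Ce^{\|\im\vartheta\|_\infty}|\vartheta|$. For real $f$ with $|f|<\infty$, the following hold.
\begin{itemize}
\item[i)] $\|\Gamma(e^fPe^{-f})\|=\exp(2\|f\|^2_{1/2})$ on the full Fock space.
\item[ii)] $e^fPe^{-f}-P=\sum_is_i|f_i\rangle\langle f'_i|$ with unit vectors and $\prod_i(1+C_1s_i)\leq e^{C|f|}\|\Gamma(e^fPe^{-f})\|$, where $C$ depends on $C_1$.
\item[iii)] The squared cosines of the principal angles between the ranges of $e^fP$ and $e^f(1-P)$ add up to at most $C\|f\|_{1/2}^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The first bound follows from $\|[z^k,P]\|_1=|k|$ and Duhamel's formula.

Take $P=P_{[0,\infty)}$ and put $u=\exp(\sum_{k<0}f_kz^k-\sum_{k>0}f_kz^k)$, which is unimodular. Then $e^fPe^{-f}$ is the skew projection on the range of $uP$ along the range of $u^{-1}(1-P)$. Its nonzero singular values are the inverses of those of the Toeplitz operator $T(u^2)$. So i) is Widom's identity $\det T(a)T(a^{-1})=\exp\sum_{k\geq1}k(\log a)_k(\log a)_{-k}$ \cite[Ch. 10]{BS}.

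The cosines $c_j$ in iii) are the singular values of the Hankel operator $(1-P)u^2P$. Hence $\sum c_j\leq C|f|$ and $\sum c_j^2\leq C\|f\|^2_{1/2}$. The operator $e^fPe^{-f}-uPu^{-1}$ has singular values $c_j(1-c_j^2)^{-1/2}$, and the norm in i) equals $\prod_j(1-c_j^2)^{-1/2}$. Together with $\|uPu^{-1}-P\|_1\leq C|f|$, this gives ii).
\end{proof}

\begin{lemma}\label{tf:lem}
Let $I$ be an interval of $n$ sites, and let $\sa$ be an arc of length $2\pi M/n$. Let $P^0$ project on the plane waves on $I$ with momenta in $\sa\cap2\pi\mathbb{Z}/n$. Then
\begin{gather*}
\|[1_\sa,P_I]\|_1\leq C\log(2+M),\qquad\|1_\sa P_I\|_1\leq C(1+M),\\
\|1_\sa P_I-P^0\|_1\leq C(1+M^{2/3}).
\end{gather*}
\end{lemma}
\begin{proof}
By \cite[Thm. 2]{KRD}, the operator $P_I1_\sa P_I$ has at most $C\log(2+M)\log(1/\ve)$ eigenvalues in $(\ve,1-\ve)$, for $\ve<1/2$. Its trace is $M$. This gives the first two bounds. It also shows that $1_\sa P_I$ is within trace distance $C\log(2+M)$ of an operator of rank at most $2M$. Integrating the Fej\'er kernel shows that the squared Hilbert-Schmidt norm of $1_\sa P_I-P^0$ is $O(\log(2+M))$. The third bound now follows from the Cauchy-Schwarz inequality.
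\end{proof}

\begin{lemma}\label{symbol:lem}
If $Y_2>Y_1$, then $\|(1-P[Y_1])P[Y_2]\|_1=O(1)$ as $L\to\infty$. Assign to $P[Y]$ the symbol $1_{y>Y(\xi)}$, and to a Riemann integrable function $f$ the symbol $f(\xi)$. Let $X$ be a fixed noncommutative polynomial in such operators, with symbol $\sigma_X$, and let $\Pi=P[Y_1]-P[Y_2]$. Then $L^{-1}\|X\Pi\|_1$ and $L^{-1}\operatorname{Tr}X\Pi$ converge to the integrals of $|\sigma_X|$ and $\sigma_X$, respectively, over $Y_1<y<Y_2$.
\end{lemma}
\begin{proof}
The first assertion concerns a Hankel operator whose symbol has a phase with derivative at least $cL$. It follows by integration by parts.

This assertion allows us to compress all operators to an interval of $O(L)$ sites. Cut the circle into arcs of length $\delta$. By Lemma \ref{tf:lem}, their indicators commute with the compressed operators up to $O(\log L)$ in trace norm. On one arc we may modify $Y$ outside the arc, so that it stays within $O(\delta)$ of a constant. By the first assertion, $P[Y]$ is then squeezed between two half-line projections at distance $O(\delta L)$. Replacing it by one of them costs $O(\delta^2L)$ on this arc. Replace each $f$ by a constant on the arc as well. The resulting operators commute up to $O(\log L)$, and the claim is immediate for them. Finally let $\delta\to0$.
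\end{proof}

\end{document}
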